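\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}
\newcommand{\g}{\mathfrak}
\newcommand{\bb}{\backslash}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\Ga}{\Gamma}
\newcommand{\ep}{\varepsilon}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ad}{\operatorname{ad}}

\begin{document}
\title{A limit formula for periods of relative discrete series in compact quotients.}
\author{Claude}
\date{Autonomous unpublished manuscript}
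\maketitle

\begin{abstract}
Let $G/H$ be a semisimple symmetric space and let $\pi$ be a relative discrete series with nonzero $(\g g,K)$-cohomology. We prove an analogue for $H$-periods of the limit multiplicity formula of de George and Wallach, provided that the parameter of $\pi$ avoids certain explicit walls, which we call de Sitter walls. It follows that $\pi$ occurs with a nonzero period in $L^2(\Ga\bb G)$ for some cocompact arithmetic lattice $\Ga$. We do not need $\pi$ to be integrable, to be isolated, or to have a relative pseudocoefficient. On a de Sitter wall the formula can fail. There we use Galois conjugation to prove, in particular, that every relative discrete series of a space $G_\C/G_\R$ is a component of an automorphic representation with a nonzero period.
\end{abstract}

\section{Introduction}

By a theorem of de George and Wallach \cite{DGW}, every discrete series of a connected linear semisimple group $G$ occurs in $L^2(\Ga\bb G)$ when the cocompact lattice $\Ga$ is deep enough. Its multiplicity is asymptotic to the covolume times the formal degree.

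Now let $\pi$ be a relative discrete series of a symmetric space $G/H$. The corresponding problem is to realize $\pi$ in some $L^2(\Ga\bb G)$ with a nonzero period over $(\Ga\cap H)\bb H$. Delorme and Harinck \cite{DH} solved it for a family of relative discrete series of the complex and quaternionic hyperbolic spaces, by constructing relative pseudocoefficients. They also showed that these test functions often do not exist. For instance, there are none on the spaces $G_\C/G_\R$.\medskip

In this article we solve the problem for all semisimple symmetric spaces and all \emph{cohomological} relative discrete series, with one explicit kind of exception. Cohomological means that $\pi$ has the infinitesimal character of a finite dimensional representation of $G$. Such a $\pi$ is given by a positive system of restricted roots and a dominant weight $\lambda$. We say that it lies on a \emph{de Sitter wall} if $\lambda$ is orthogonal to a simple root of noncompact multiplicity one (see Definition \ref{wall}). The model is the de Sitter space $SO_0(n,1)/SO_0(n-1,1)$ with $\lambda=0$.

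Suppose that $\pi$ lies on no de Sitter wall, and let $\mu$ be its lowest $K$-type. Let $(\Ga_n)$ be cocompact lattices, meeting $H$ in cocompact lattices, for which the cycle defined by $H$ has embedded tubular neighborhoods of radius tending to infinity. Our main result (Theorem \ref{main}) is the formula
\begin{equation}\label{intro}
\lim_{n\to\infty}\ \frac{1}{\vol((\Ga_n\cap H)\bb H)}\sum_{\phi}\Big|\int_{(\Ga_n\cap H)\bb H}\phi(h)\,dh\Big|^2=\sum_\psi|\psi(H)|^2>0 .
\end{equation}
Here $\phi$ and $\psi$ run over orthonormal bases of the vectors of type $\mu$ in the $\pi$-isotypic parts of $L^2(\Ga_n\bb G)$ and $L^2(H\bb G)$. Consequently $\pi$ occurs with a nonzero period for some cocompact arithmetic lattice (Theorem \ref{occur}). When the period comes from a geometric cycle, the class of this cycle has a nonzero $\pi$-component (Corollary \ref{cycles}).

The condition on walls always holds if $\lambda$ is regular. It holds for every $\lambda$ on group manifolds, where (\ref{intro}) is the formula of \cite{DGW}. It also holds for every $\lambda$ on all hyperbolic spaces other than de Sitter spaces, and on all spaces for which $G/K$ is Hermitian and the involution is holomorphic.\medskip

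Tong and Wang \cite{TW} obtained the nonvanishing of cycles for sufficiently regular $\lambda$, using Poincar\'e series of Flensted-Jensen functions. Burger, Li and Sarnak \cite{BLS} showed that $\pi$ is always a \emph{limit} of automorphic representations. The closest work is that of Bergeron \cite{B2,B3}, continuing \cite{BC}. He passes from a limit to an actual occurrence when $\pi$ is isolated ``under the condition $d=0$'', in the unitary or in the automorphic dual. In the unitary dual this often fails (see \cite{V3} and \cite{B2}), notably for the discrete series of $G$ with trivial coefficients. In the automorphic dual it is a statement of the type of Selberg's $3/16$ theorem. We make no such hypothesis. For example, (\ref{intro}) applies to $E_{6(-14)}/SU(4,2)\cdot SU(2)$ with $\lambda=0$, where $\pi$ is a limit of complementary series. Another method, due to Millson and Raghunathan \cite{MR} (see also \cite{RS}), proves the nonvanishing of cycles by intersection numbers. In general it does not tell which representation carries the class.\medskip

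The relative trace formula shows easily that periods concentrate near $\pi$. The difficulty is to exclude that they are carried by complementary series tending to $\pi$. A period defines a closed cochain $T$. In a representation with a small Laplace eigenvalue $\ep>0$, the differential has size $\sqrt\ep$, and this factor cancels from the equation $dT=0$. What remains is an inequality, uniform in $\ep$, which bounds the period on $\mu$ by the periods on certain other $K$-types (Proposition \ref{key}). Off the de Sitter walls these other $K$-types carry no Plancherel mass at $\ep=0$. So the complementary series contribute nothing in the limit.\medskip

On a de Sitter wall (\ref{intro}) can be false (Remark \ref{sharp}). We then use an automorphism of $\C$ to exchange $\lambda$ with a regular weight placed at a compact place of a number field. This proves that \emph{every} relative discrete series of $G_\C/G_\R$ is a component of an automorphic representation with a nonzero period (Theorem \ref{galois} and Corollary \ref{complex}), at the price of a nontrivial component at the compact place. The other de Sitter walls are only partly covered, and we do not treat relative discrete series which are not cohomological. Unlike in \cite{DH}, our lattices may depend on $\pi$.\medskip

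Section \ref{S2} extracts from the relative trace formula a convergence statement for spectral measures. Section \ref{S3} studies the $K$-types adjacent to $\mu$, and section \ref{S4} proves (\ref{intro}). Lattices are constructed in section \ref{S5}. Section \ref{S6} deals with de Sitter walls and with $G_\C/G_\R$.

\section{The relative trace formula and spectral measures.}\label{S2}

Let $G$ be a connected linear semisimple Lie group, possibly with compact factors. Let $\sigma$ be an involution of $G$ and $H$ an open subgroup of $G^\sigma$. We fix a Cartan involution $\theta$ commuting with $\sigma$ and put $K=G^\theta$, $K_H=K\cap H$. We write $\g g=\g k\oplus\g p=\g h\oplus\g q$ for the eigenspace decompositions, $B$ for the Killing form and $\mathsf C$ for the Casimir element. Haar measures on $G$ and $H$ are fixed. A relative discrete series is an irreducible subrepresentation of $L^2(H\bb G)$.

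We call a cocompact lattice $\Ga$ of $G$ \emph{compatible} if $\Ga_H:=\Ga\cap H$ is cocompact in $H$. The period
$$\xi_\Ga(\phi)=\int_{\Ga_H\bb H}\phi(h)\,dh$$
is then an $H$-invariant distribution vector of $L^2(\Ga\bb G)$. The evaluation $\delta$ at the origin is one of $L^2(H\bb G)$. For $f\in C_c^\infty(G)$, their generalized matrix coefficients are (see \cite[\S2]{DH})
\begin{equation}\label{RTF}
c_{\xi_\Ga,\xi_\Ga}(f)=\int_{(\Ga_H\bb H)^2}\sum_{\gamma\in\Ga}f(h_1^{-1}\gamma h_2)\,dh_1\,dh_2,\qquad c_{\delta,\delta}(f)=\int_Hf(h)\,dh.
\end{equation}

\begin{defi}
A sequence $(\Ga_n)$ of compatible lattices \emph{unfolds around $H$} if, for every compact set $C\subset G$, we have $\Ga_n\cap HCH\subset H$ for large $n$.
\end{defi}

This is the precise form of the condition on tubular neighborhoods in the introduction. The following lemma is a standard separability argument (compare \cite{B1}).

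\begin{lem}\label{tower}
Let $\Ga$ be a compatible lattice with $\Ga\cap G^\sigma\subset H$. Some sequence of finite index subgroups of $\Ga$, all containing $\Ga_H$, unfolds around $H$. If $\Ga$ is a congruence subgroup and $\sigma$ is rational, they may be taken to be congruence subgroups.
\end{lem}
\begin{proof}
The matrix entries of $\Ga$ and $\sigma(\Ga)$ generate a finitely generated domain. It has a decreasing sequence of ideals $I_n$ of finite index with zero intersection. The groups $\Ga_n=\{\gamma\in\Ga;\ \sigma(\gamma)\equiv\gamma \bmod I_n\}$ have finite index, and their intersection is $\Ga_H$. Since $\Ga_H\bb H$ is compact, $\Ga\cap HCH$ is a finite union of double cosets of $\Ga_H$. Each of them other than $\Ga_H$ is disjoint from $\Ga_n$ for large $n$. In the congruence case we take the matrix entries in the number field.
\end{proof}

Let $\tau$ be a $K$-type, with isotypic projection $P_\tau$. Let $c$ be a real number such that the self-adjoint operator $D=c-\mathsf C$ is nonnegative on the vectors of type $\tau$ in every unitary representation. Let $\xi$ be a distribution vector of a unitary representation. For a bounded Borel set $I$, the range of $1_I(D)P_\tau$ consists of smooth vectors. The square of the norm of $\xi$ on this range defines a measure in $I$, of polynomial growth on $[0,\infty[$. We denote by $\nu_\tau$ the measure attached to $\delta$. We denote by $\nu_{\tau,\Ga}$ the measure attached to $\xi_\Ga$, divided by $\vol(\Ga_H\bb H)$.

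\begin{prop}\label{conv}
If $(\Ga_n)$ unfolds around $H$, then for all small $\ep>0$
$$\limsup_n\nu_{\tau,\Ga_n}([0,\ep])\le\nu_\tau([0,\ep]),\qquad \liminf_n\nu_{\tau,\Ga_n}([0,\ep])\ge\nu_\tau(\{0\}).$$
\end{prop}
\begin{proof}
Let $\varphi$ be an even function with Fourier transform in $C_c^\infty(\R)$. On functions of type $\tau$ on $G$, the operator $D$ is of Laplace type on a homogeneous bundle over $G/K$. By finite propagation speed \cite{CGT}, $\varphi(\sqrt D)P_\tau$ is given on $L^2(G)$ by some $f\in C_c^\infty(G)$. The same $f$ gives $\varphi(\sqrt D)P_\tau$ in every unitary representation, by uniqueness for the wave equation applied to matrix coefficients. For large $n$, only the elements of $\Ga_n\cap H$ contribute to (\ref{RTF}). Hence
$$\int\varphi(\sqrt x)\,d\nu_{\tau,\Ga_n}(x)=\int_Hf(h)\,dh=\int\varphi(\sqrt x)\,d\nu_\tau(x)\qquad\text{for large }n.$$
Lift the measures to even measures in the variable $s=\pm\sqrt x$. Fix $\varphi_0\ge0$ as above with $\varphi_0(0)=1$, and take $\varphi(s)=\varphi_0(s)\cos(ts)$ for $t\in\R$. By L\'evy's continuity theorem, the lifted measures multiplied by $\varphi_0$ converge weakly. As $\varphi_0>0$ near $0$, both inequalities follow.
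\end{proof}

\section{Cohomological relative discrete series.}\label{S3}

\subsection{Preliminaries.}

We assume that $G/H$ has relative discrete series. By \cite{OM}, there is a subspace $\g t\subset\g k\cap\g q$ which is maximal abelian in $\g q$. Its centralizer is $\g l=\g t\oplus\g m$ with $\g m\subset\g h$; in particular $\g l\cap\g p\subset\g h$. Let $\g c\supset\g t$ be a Cartan subalgebra of $\g k$. From now on, subspaces of $\g g$ other than $\g t$ and $\g c$ are tacitly complexified.

We write $\Delta(\cdot)$ for the weights of $\g c$ in a space. The nonzero weights $\beta$ of $\g p$ have multiplicity one, with weight spaces $\g p_\beta$. For $\gamma\in i\g c^*$ we put $\gamma'=-\sigma\gamma$. It has the same restriction to $\g t$ as $\gamma$, and $\gamma'=\gamma$ means that $\gamma\in i\g t^*$. For $y\in i\g c$, let $\g l_y$ be the kernel of $\ad y$ and $\g u_y$ the sum of its positive eigenspaces.

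The roots of $\g t$ in $\g g$ form a root system $\Sigma$, possibly not reduced, with root spaces $\g g_\alpha$. We fix compatible positive systems for $(\g k,\g t)$ and $(\g k,\g c)$, and identify $K$-types with their highest weights. We only consider positive systems $\Sigma^+$ containing the one of $(\g k,\g t)$. This is no restriction, up to conjugation by $K$. Given $\Sigma^+$, we choose $x\in i\g t$ defining it and put
$$\g u=\g u_x,\qquad N=\Delta(\g u\cap\g p),\qquad R=\dim\g p\cap\g q .$$
The sets $N$ and $\Delta(\g u\cap\g k)$ are stable under $\gamma\mapsto\gamma'$. Since $\sigma\g g_\alpha=\g g_{-\alpha}$,
\begin{equation}\label{proj}
\text{the orthogonal projection }\g u\cap\g p\to\g p\cap\g q\text{ is an isomorphism.}
\end{equation}
So $N$ has $R$ elements.

We shall use the Cartan--Helgason theorem (see \cite[Ch.~V, \S4]{He}) in the following form. Let $K'$ be an open subgroup of $K^\sigma$ and $M'$ the centralizer of $\g t$ in $K'$. Then $K'=K'_0M'$. A $K$-type has a nonzero $K'$-fixed vector if and only if $M'$ fixes its highest weight vector. In that case the fixed vectors form a line, which is not orthogonal to the highest weight vector.\medskip

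Let $E$ be an irreducible finite dimensional representation of $G$, with a scalar product invariant under the compact form. Put $W^j=\Lambda^j\g p\otimes E$ and $W=\bigoplus W^j$. Let $\omega_y$ span the top exterior power of $\g u_y\cap\g p$. The eigenspace of $y$ in $W$ for its largest eigenvalue is
\begin{equation}\label{top}
W[y]=\omega_y\wedge\Lambda(\g l_y\cap\g p)\otimes E^{\g u_y}.
\end{equation}

Let $(\varpi,V)$ be an irreducible unitary representation, and let $\ep(V)=\mathsf C_E-\mathsf C_V$ be the difference of the Casimir eigenvalues. The complex computing $H^*(\g g,K;V\otimes E^*)$ is $C^j(V)=\Hom_K(W^j,V)$, with the Hilbert--Schmidt norm. Let $(X_i)$ be a real orthonormal basis of $\g p$, let $\iota_i$ be the contraction by $X_i$, and put $\partial=\sum\iota_i\otimes X_i$ on $W$. Then
\begin{equation}\label{d}
\begin{aligned}
(dc)(w)&=\sum\varpi(X_i)\,c(\iota_iw)-c(\partial w),\\
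(d^*c)(w)&=-\sum\varpi(X_i)\,c(X_i\wedge w)-c(\partial^*w).
\end{aligned}
\end{equation}
Kuga's lemma \cite[Ch.~II, \S2]{BW} reads
\begin{equation}\label{kuga}
\|dc\|^2+\|d^*c\|^2=\ep(V)\|c\|^2 .
\end{equation}
In particular, section \ref{S2} applies to every $K$-type of $W$, with $D=\mathsf C_E-\mathsf C$.

We call a $K$-type $\tau$ \emph{special, with parameter $y$}, if $y\in i\g c$ is $K$-dominant, $E^{\g u_y}$ is a line $\C v_y$ killed by $\g l_y\cap\g p$, and $\tau$ is the weight of $\omega_y\otimes v_y$. All vectors of weight $\tau$ then lie in $W[y]$. So $r(\tau):=\dim\g u_y\cap\g p$ is the least $j$ such that $\tau$ occurs in $W^j$.

\begin{theo}[\cite{VZ}, \cite{V1}]\label{VZ}
For each special $\tau$ there is a unique irreducible unitary representation $A_\tau$ which contains $\tau$ and has $\ep(A_\tau)=0$. It is cohomologically induced from $\g l_y+\g u_y$ and the character $E^{\g u_y}$, and $\tau$ is its only $K$-type in common with $W$. Every irreducible unitary $V$ with $\ep(V)=0$ which has a $K$-type in common with $W$ is one of the $A_\tau$.
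\end{theo}

The relative discrete series are described as follows. Here $M$ is the centralizer of $\g t$ in $K_H$, and $\rho$ is the half sum of a positive system of $\g g$ containing the roots of $\g u$.

\begin{theo}[\cite{FJ}, \cite{OM}, \cite{Sc}, \cite{V2}]\label{DS}
Consider the pairs $(\Sigma^+,\lambda)$, with $\lambda\in i\g t^*$ extended by zero on $\g m$, such that $\langle\lambda+\rho(\g u),\alpha\rangle>0$ for $\alpha\in\Sigma^+$ and such that $\mu=\lambda+2\rho(\g u\cap\g p)$ defines a character of $Z_K(\g t)$ trivial on $M$.
\begin{enumerate}
\item Every relative discrete series is cohomologically induced from $\g l+\g u$ and $\lambda$ for such a pair, and has infinitesimal character $\lambda+\rho$.
\item If $\mu$ is $K$-dominant, $L^2(H\bb G)$ contains a function of type $\mu$ and infinitesimal character $\lambda+\rho$ which takes the value $1$ at the origin.
\end{enumerate}
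\end{theo}

Let $\Pi(E)$ be the set of $K$-types $\mu=\lambda+2\rho(\g u\cap\g p)$ which have a nonzero $K_H$-fixed vector, where $\Sigma^+$ is such that $E^{\g u}$ is a line $\C v_\lambda$ of weight $\lambda$ killed by $\g m$. Such a $\mu$ lies in $i\g t^*$ and is special with parameter $x$. By (\ref{top}), the $\mu$-isotypic part $W^R_\mu$ of $W^R$ is irreducible, with highest weight vector $w_\mu=\omega_x\otimes v_\lambda$.

\begin{cor}\label{param}
The relative discrete series with the infinitesimal character of $E$ are the $A_\mu$, $\mu\in\Pi(E)$. For each of them $\nu_\mu(\{0\})>0$.
\end{cor}
\begin{proof}
By the two theorems, it is enough to check that in Theorem \ref{DS}, if $\lambda+\rho$ is regular and integral, then it is dominant. Write $\lambda+\rho=\eta+\rho_{\g l}$ with $\eta=\lambda+\rho(\g u)$, which is orthogonal to the roots of $\g l$. Let $a$ be a root of $\g u$ and put $b=\langle\eta,a^\vee\rangle>0$, $k=-\langle\rho_{\g l},a^\vee\rangle$. Suppose that $b\le k$. In the dual Lie algebra, $2\rho_{\g l}$ is the semisimple element of a principal $\g{sl}_2$ of the dual of $\g l$. So $\rho_{\g l}$ takes all the values $-k,-k+1,\dots,k$ on the coroots where $\eta$ equals $b$. As $k-b$ is an integer, $-b$ is one of these values. This contradicts regularity.
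\end{proof}

\begin{defi}\label{wall}
A simple root $\alpha$ of $\Sigma^+$ is a \emph{de Sitter root} if $(\g g_\alpha\oplus\g g_{2\alpha})\cap\g p$ has dimension one. We say that $A_\mu$, $\mu\in\Pi(E)$, \emph{lies on a de Sitter wall} if $\langle\lambda,\alpha\rangle=0$ for some de Sitter root $\alpha$.
\end{defi}

If $\beta\ne\beta'$ for all $\beta\in N$, the spaces $\g g_\alpha\cap\g p$ have even dimension and there is no de Sitter root. This is so for group manifolds. It is also so when $G/K$ is Hermitian and $\sigma$ is holomorphic, since the complex structure then lies in $\g c\cap\g m$. In rank one there is a de Sitter root only if $R=1$.

\subsection{$K$-types adjacent to the lowest $K$-type.}

We fix $\mu\in\Pi(E)$, with its data $\Sigma^+$ and $\lambda$. The next lemma is a variant with coefficients of a lemma of \cite[\S1]{B2}.

\begin{lem}\label{adj}
Let $\tau$ be special with parameter $y$, and suppose that it occurs in $\g p\otimes\mu$. Then one of the following holds.
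\begin{enumerate}
\item $\tau$ and $\mu$ agree on $\g t$, and $r(\tau)\ge R$.
\item $\tau=\mu-\beta$ with $\beta\in N$, and $r(\tau)=R-1$. Moreover $E^{\g u_y}=\C v_\lambda$ and
$$\Delta(\g u_y\cap\g p)=N-\{\beta\},\qquad \g l_y\cap\g p=\g p_\beta\oplus(\g l\cap\g p)\oplus\g p_{-\beta}.$$
\end{enumerate}
\end{lem}
\begin{proof}
We have $\tau=\mu+\gamma$ with $\gamma\in\Delta(\g p)$. Since $\mu(x)$ is the largest eigenvalue of $x$ in $W$, we have $\gamma(x)\le0$. If $\gamma(x)=0$, then $\gamma$ vanishes on $\g t$ and the vectors of weight $\tau$ lie in $W[x]$. This is the first case.

Otherwise $\gamma=-\beta$ with $\beta\in N$. Deleting the factor in $\g p_\beta$ from $w_\mu$ gives a vector of weight $\tau$, which therefore lies in $W[y]$. Hence $v_\lambda$ spans $E^{\g u_y}$ and $\Delta(\g u_y\cap\g p)\subset N-\{\beta\}$. These two sets have the same sum $\tau-\lambda$, and $x$ is positive on $N$. So they are equal, and this determines $\g l_y\cap\g p$.
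\end{proof}

\begin{lem}\label{real}
In the second case of Lemma \ref{adj}, if $\beta'=\beta$, then $A_\mu$ lies on a de Sitter wall.
\end{lem}
\begin{proof}
Put $z=y-\sigma y\in i\g t$, so that $\gamma(z)=\gamma(y)+\gamma'(y)$. Then $z$ is positive on $N-\{\beta\}$, zero on $\beta$, and nonnegative on $\Delta(\g u\cap\g k)$. So $z$ is dominant for $\Sigma^+$, and $\g u\cap\g l_z\cap\g p=\g p_\beta$. The algebra $\g u\cap\g l_z$ is generated by the $\g g_\alpha$ with $\alpha$ simple and $\alpha(z)=0$. One of them is therefore not contained in $\g k$. For this $\alpha$ we have $(\g g_\alpha\oplus\g g_{2\alpha})\cap\g p=\g p_\beta$ and $\alpha=\beta$. Finally $\g p_{\pm\beta}$ kill $v_\lambda$, hence so does their bracket, and $\langle\lambda,\alpha\rangle=0$.
\end{proof}

\begin{lem}\label{nonreal}
In the second case of Lemma \ref{adj}, if $\beta'\neq\beta$, then the map
$$a:\g p\otimes W^R_\mu\to W^{R+1},\qquad a(X\otimes w)=X\wedge w,$$
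is nonzero on the component of type $\tau=\mu-\beta$.
\end{lem}
\begin{proof}
Put $\g k_y=\g l_y\cap\g k$ and $\g p_y=\g l_y\cap\g p$. Choose $X_{\pm\beta}\in\g p_{\pm\beta}$ such that $\beta([X_\beta,X_{-\beta}])=2$. We claim that
\begin{equation}\label{center}
\beta(z)\ne0\text{ for some $z$ in the center of }\g k_y .
\end{equation}
Granting this, $X\wedge X'\mapsto B(z,[X,X'])$ is a $\g k_y$-invariant linear form on $\Lambda^2\g p_y$ which does not vanish at $X_\beta\wedge X_{-\beta}$. So the projection $\kappa$ of $X_\beta\wedge X_{-\beta}$ on the $\g k_y$-invariants is nonzero. The vector $\omega_y\wedge\kappa\otimes v_\lambda$ is a highest weight vector of weight $\tau$. It is not orthogonal to $a(X_{-\beta}\otimes w_\mu)$, which is a nonzero multiple of $\omega_y\wedge X_\beta\wedge X_{-\beta}\otimes v_\lambda$. The lemma follows.\medskip

Suppose that (\ref{center}) is false. Put $e=\ad X_\beta$, $f=\ad X_{-\beta}$ and $h=[e,f]$. We first find $Y$ such that
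\begin{equation}\label{Y}
0\ne Y\in\g l\cap\g p,\qquad hY=0,\qquad efY=feY=2Y .
\end{equation}
The center of $\g k_y$ acts trivially on the $\g k_y$-module generated by $X_\beta$, so $x$ has trace zero there. The eigenvalues of $x$ in $\g p_y$ are $0$ and the simple eigenvalues $\pm\beta(x)$. Hence this module contains $X_{-\beta}$. It follows that $X_{-\beta}$ is equal to $[Z_1,X_\beta]$ or to $[Z_2,[Z_1,X_\beta]]$, for root vectors $Z_i\in\g k_y$ with negative $x$-eigenvalues. The first case is impossible, as $B([Z_1,X_\beta],X_\beta)=0$. In the second case $Y=eZ_1$ is a weight vector in $\g l\cap\g p$, and $B([Z_2,Y],X_\beta)\ne0$ gives $eY\neq0$. Also $e^2Y=f^2Y=0$, because $\pm2\beta(x)$ are not eigenvalues of $x$ in $\g p_y$. Now $Y$ is an eigenvector of $h$ in the image of $e$, with $e^2Y=f^2Y=0$ and $eY\ne0$. By the representation theory of $\g{sl}_2$, it is a zero weight vector in a sum of three dimensional modules. This is (\ref{Y}).\medskip

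Put $e'=\ad\sigma X_{-\beta}$, $f'=\ad\sigma X_\beta$ and $h'=[e',f']$. The operators $e'$ and $f'$ have weights $\beta'$ and $-\beta'$. We have the following relations.
\begin{itemize}
\item $[e,f']=[e',f]=0$. Indeed $[X_\beta,\sigma X_\beta]$ lies in $\g q\cap\g l=\g t_\C$ and has the nonzero weight $\beta-\beta'$. The same argument applies to $-\beta$.
\item $h'Y=0$ and $f'e'Y=2Y$, by (\ref{Y}) and $\sigma Y=Y$.
\item $ef'Y=0$. Indeed this vector lies in $\g l\cap\g p\subset\g l_y$, whereas its $y$-eigenvalue is $-\beta'(y)$. This is nonzero since $\beta'\in N-\{\beta\}$.
\item $ee'eY=0$, because three times a root is not in $\Sigma$.
\end{itemize}
Define the real number $k$ by $[h',e]=-ke$. Applying $\sigma$ gives $[h,e']=-ke'$. Put $U_1=eY\neq0$ and $U_2=e'U_1$. Then $f'U_1=0$ and $h'U_1=-kU_1$, so $f'U_2=kU_1$. Next $eU_2=0$ and $hU_2=(2-k)U_2$, so $efU_2=(2-k)U_2$. But $fU_2=e'feY=2e'Y$. Hence
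$$2ee'Y=(2-k)U_2 .$$
Applying $f'$, we get $4U_1=k(2-k)U_1$. This is absurd, since $k(2-k)\le1$.
\end{proof}

Let $\mathcal S$ be the set of $K$-types $\tau\ne\mu$ of $W$ such that $\g p\otimes\mu$ and $\g p\otimes\tau$ have a special $K$-type in common.

\begin{lem}\label{S}
If $A_\mu$ lies on no de Sitter wall, then $\nu_\tau(\{0\})=0$ for all $\tau\in\mathcal S$.
\end{lem}
\begin{proof}
Suppose that $\nu_\tau(\{0\})\ne0$. The vectors of type $\tau$ in the kernel of $D$ generate a nonzero subrepresentation of $L^2(H\bb G)$. By Theorem \ref{VZ}, $\tau$ is special and this subrepresentation is a multiple of $A_\tau$. So $\tau\in\Pi(E)$ by Corollary \ref{param}.

Let $\tau_0$ be a special type occurring in $\g p\otimes\mu$ and in $\g p\otimes\tau$. We apply Lemma \ref{adj} to $\tau_0$ twice, once with $\mu$ and once with $\tau$ in place of $\mu$. The value of $r(\tau_0)$ shows that the same case holds both times. In the first case $\mu$ and $\tau$ agree on $\g t$, so they are equal, which is excluded. In the second case $\tau_0=\mu-\beta=\tau-\beta_1$, and the description of $\g l_y\cap\g p$ gives $\beta_1=\pm\beta$. As $\tau\ne\mu$, we get $2\beta=\mu-\tau\in i\g t^*$. This contradicts Lemma \ref{real}.
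\end{proof}

\section{A limit formula for periods.}\label{S4}

\subsection{Periods of representations with a small eigenvalue.}

\begin{lem}\label{gap}
There is $\ep_0>0$ with the following property. If $V$ is irreducible unitary and $\ep(V)\le\ep_0$, then every $K$-type common to $V$ and $W$ is special, and the terms $c(\partial w)$ and $c(\partial^*w)$ in (\ref{d}) vanish.
\end{lem}
\begin{proof}
Let $\tau$ be a $K$-type of $W$. Let $u_n\in V_n$ be unit vectors of type $\tau$, with $\ep(V_n)\to0$. The Casimir eigenvalues of $\g g$ and $\g k$ on $u_n$ are bounded, so $\|Xu_n\|$ is bounded for each $X\in\g g$. Thus the diagonal matrix coefficients of the $u_n$ are equicontinuous. A subsequence converges locally uniformly to a nonzero function of positive type, of $K$-type $\tau$ and killed by $D$. Disintegrating the associated representation, we find an irreducible $V$ which contains $\tau$ and has $\ep(V)=0$. So $\tau$ is special by Theorem \ref{VZ}. Since $W$ has finitely many $K$-types and $\ep(V)\ge0$ by (\ref{kuga}), the first assertion follows.

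For the second, it is enough to see that the $K$-maps $\partial$ and $\partial^*$ vanish on the special isotypic components. The highest weight vectors of such a component lie in $W[y]$. Write $\partial$ and $\partial^*$ in dual bases of weight vectors of $\g p$. On $W[y]$, each term either vanishes on the exterior factor or applies to $v_y$ an element of $(\g l_y+\g u_y)\cap\g p$. So it is zero.
\end{proof}

Let $\omega_{\g q}$ span $\Lambda^R(\g p\cap\g q)$. By (\ref{proj}), it is not orthogonal to $\omega_x$.

\begin{lem}\label{t}
There is $v\in E$ such that $t=\omega_{\g q}\otimes v$ is fixed by $K_H$ and has a nonzero projection $t_\mu$ on $W^R_\mu$.
\end{lem}
\begin{proof}
The group $K_H$ acts on $\omega_{\g q}$ by a sign character $\chi$, trivial on $(K_H)_0$. By (\ref{proj}), $M$ acts on $\omega_x$ by $\chi$. It fixes $w_\mu$, so it acts on $v_\lambda$ by $\chi$. By the Cartan--Helgason theorem, the $K$-module generated by $v_\lambda$ has a line $\C v$ of $(K_H)_0$-fixed vectors, and $(v,v_\lambda)\ne0$. The group $M$ preserves this line, so it acts on it by $\chi$. Hence $t$ is fixed by $K_H=(K_H)_0M$, and $(t,w_\mu)\ne0$.
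\end{proof}

If $\xi$ is a distribution vector of an irreducible unitary $V$, let $\xi_\tau\in V$ be the vector which represents its restriction to the $\tau$-isotypic part.

\begin{prop}\label{key}
Suppose that $A_\mu$ lies on no de Sitter wall. There is a constant $C$ such that, for every irreducible unitary $V$ with $0<\ep(V)\le\ep_0$ and every $H$-invariant distribution vector $\xi$ of $V$,
$$\|\xi_\mu\|^2\le C\sum_{\tau\in\mathcal S}\|\xi_\tau\|^2 .$$
\end{prop}
\begin{proof}
The constants $C_i$ below do not depend on $V$ or $\xi$. Put $\ep=\ep(V)$. Define $T\in C^R(V)$ by
$$(c,T)=\xi(c(t)),\qquad c\in C^R(V),$$
and write $T=\sum T_\tau$ according to the isotypic components of $W^R$. Clearly $\|T_\tau\|\le\|t\|\,\|\xi_\tau\|$. The vector $\xi_\mu$ is fixed by $K_H$, so there is a $K$-map $c:W^R_\mu\to V$ with $c(t_\mu)=\xi_\mu$. Its norm is $(\dim\mu)^{1/2}\|\xi_\mu\|/\|t_\mu\|$, and $(c,T)=\|\xi_\mu\|^2$. Hence $\|\xi_\mu\|\le C_1\|T_\mu\|$. It remains to prove that
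\begin{equation}\label{goal}
\|T_\mu\|\le C_2\sum_{\tau\in\mathcal S}\|T_\tau\| .
\end{equation}

\emph{The cochain $T$ is closed.} Choose the basis $(X_i)$ adapted to the decomposition $\g p=(\g p\cap\g h)\oplus(\g p\cap\g q)$. For $c\in C^{R+1}(V)$, Lemma \ref{gap} gives
$$(d^*c,T)=-\sum_i\xi\big(\varpi(X_i)\,c(X_i\wedge t)\big).$$
If $X_i\in\g q$, then $X_i\wedge t=0$. If $X_i\in\g h$, then $\xi\circ\varpi(X_i)=0$. So $dT=0$.\medskip

\emph{Comparison of $dT_\mu$ and $d^*T_\mu$.} Define $K$-maps on $\g p\otimes W^R_\mu$ by $\Phi(X_i\otimes w)=\varpi(X_i)T_\mu(w)$ and $b(X_i\otimes w)=\iota_iw$. With $a$ as in Lemma \ref{nonreal}, formulas (\ref{d}) become
$$dT_\mu=\Phi\circ a^*,\qquad d^*T_\mu=-\Phi\circ b^* .$$
Suppose that $d^*T_\mu$ is nonzero on the component of type $\tau$ of $W^{R-1}$. Then $\tau$ is special by Lemma \ref{gap}, it occurs in $\g p\otimes\mu$, and $r(\tau)<R$. So $\tau=\mu-\beta$ as in the second case of Lemma \ref{adj}, and $\beta'\ne\beta$ by Lemma \ref{real}. As $\beta$ has multiplicity one in $\g p$, the $\tau$-component of $\g p\otimes W^R_\mu$ is irreducible. On it, $b^*b$ is a scalar, and $a^*a$ is a positive scalar by Lemma \ref{nonreal}. These scalars do not depend on $V$. Summing over $\tau$, we get $\|d^*T_\mu\|\le C_3\|dT_\mu\|$. By (\ref{kuga}),
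\begin{equation}\label{low}
\sqrt\ep\,\|T_\mu\|\le C_4\|dT_\mu\| .
\end{equation}

\emph{Conclusion.} As above, $dT_\tau$ factors through $\g p\otimes W^R_\tau$. Its $K$-types are special by Lemma \ref{gap}. So $(dT_\tau,dT_\mu)=0$ unless $\tau=\mu$ or $\tau\in\mathcal S$. From $(dT,dT_\mu)=0$ and (\ref{kuga}) we obtain
$$\|dT_\mu\|\le\sum_{\tau\in\mathcal S}\|dT_\tau\|\le\sqrt\ep\sum_{\tau\in\mathcal S}\|T_\tau\| .$$
Combining this with (\ref{low}) and dividing by $\sqrt\ep>0$ gives (\ref{goal}).
\end{proof}

\subsection{The limit formula and geometric cycles.}

\begin{theo}\label{main}
Let $\pi$ be a cohomological relative discrete series of $G/H$ which lies on no de Sitter wall, and let $\mu$ be its lowest $K$-type. Let $(\Ga_n)$ be a sequence of compatible lattices which unfolds around $H$. Then
$$\lim_{n\to\infty}\frac{1}{\vol((\Ga_n\cap H)\bb H)}\sum_\phi|\xi_{\Ga_n}(\phi)|^2=\sum_\psi|\psi(H)|^2>0,$$
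where $\phi$ and $\psi$ run over orthonormal bases of the vectors of type $\mu$ in the $\pi$-isotypic components of $L^2(\Ga_n\bb G)$ and $L^2(H\bb G)$. In particular, $\pi$ occurs in $L^2(\Ga_n\bb G)$ with a nonzero period for all large $n$.
\end{theo}
\begin{proof}
We have $\pi=A_\mu$ with $\mu\in\Pi(E)$ for some $E$. By Theorem \ref{VZ}, the formula to be proved is $\lim\nu_{\mu,\Ga_n}(\{0\})=\nu_\mu(\{0\})$. The right hand side is positive by Corollary \ref{param}.

Letting $\ep\to0$ in Proposition \ref{conv} gives $\limsup\nu_{\mu,\Ga_n}(\{0\})\le\nu_\mu(\{0\})$. For the converse, let $0<\ep\le\ep_0$ be small. Decompose $L^2(\Ga_n\bb G)$ into irreducible representations, and sum Proposition \ref{key} over the summands $V$ with $0<\ep(V)\le\ep$. We get
$$\nu_{\mu,\Ga_n}(\{0\})\ge\nu_{\mu,\Ga_n}([0,\ep])-C\sum_{\tau\in\mathcal S}\nu_{\tau,\Ga_n}([0,\ep]).$$
By Proposition \ref{conv},
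$$\liminf_n\nu_{\mu,\Ga_n}(\{0\})\ge\nu_\mu(\{0\})-C\sum_{\tau\in\mathcal S}\nu_\tau([0,\ep]).$$
The last sum tends to $0$ with $\ep$, by Lemma \ref{S}.
\end{proof}

Suppose now that $H$ is connected, that $E$ has a nonzero $H$-fixed vector $v_H$, and that the compatible lattice $\Ga$ is torsion free. Then $\Ga_H\bb H/K_H$ is a closed oriented manifold of dimension $m=\dim\g p-R$. Restriction to it, contraction with $v_H$ and integration define a linear form
$$\per_\Ga:H^m(\Ga,E^*)\to\C .$$
For trivial $E$, this is the pairing with the totally geodesic cycle. By Matsushima's formula \cite[Ch.~VII]{BW}, $H^j(\Ga,E^*)$ is the sum of the spaces $C^j(V)$ over the irreducible summands $V$ of $L^2(\Ga\bb G)$ with $\ep(V)=0$. If $\omega_{\g h}$ is a suitable generator of $\Lambda^m(\g p\cap\g h)$, then
\begin{equation}\label{per}
\per_\Ga(c)=\xi_\Ga\big(c(\omega_{\g h}\otimes v_H)\big),\qquad c\in C^m(V).
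\end{equation}

\begin{cor}\label{cycles}
Under these assumptions on $H$ and $E$, every $\Sigma^+$ defines an element $\mu$ of $\Pi(E)$. Suppose that $A_\mu$ lies on no de Sitter wall and that the torsion free lattices $\Ga_n$ unfold around $H$. Then $\per_{\Ga_n}$ is nonzero on the $A_\mu$-component of $H^m(\Ga_n,E^*)$ for large $n$.
\end{cor}
\begin{proof}
By the Cartan--Helgason theorem for the compact form of $\g g$, the space $E^{\g u}$ is a line $\C v_\lambda$ killed by $\g m$, and $(v_H,v_\lambda)\neq0$. So the $K_H$-fixed vector $\omega_{\g q}\otimes v_H$ has a nonzero component of type $\mu$, and $\mu\in\Pi(E)$. The Hodge star is a $K$-isomorphism $W^R\to W^m$. Hence $\omega_{\g h}\otimes v_H$ also has a nonzero component of type $\mu$. For large $n$, Theorem \ref{main} gives a summand $V\simeq A_\mu$ with $\xi_\mu\ne0$. Choose $c\in C^m(V)$ which sends this component to $\xi_\mu$, and apply (\ref{per}).
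\end{proof}

\begin{rem}\label{sharp}
The hypothesis on walls cannot be dropped. Let $G=PSL(2,\R)$ and let $H$ be the diagonal subgroup. The discrete series of weight $2$ has $\lambda=0$ and lies on a de Sitter wall. Take closed hyperbolic surfaces on which the axis of $H$ projects to a separating simple closed geodesic of length tending to $0$. By the collar lemma, their fundamental groups unfold around $H$. But holomorphic $1$-forms have integral zero on a separating curve, so the left hand side of (\ref{intro}) is zero.
\end{rem}

\section{Existence of compatible arithmetic lattices.}\label{S5}

We adapt the construction of Borel \cite{Bo} to two commuting involutions. The second assertion below is classical (compare \cite{RS}).

\begin{prop}\label{forms}
\begin{enumerate}
\item There are a totally real field $F\ne\Q$, a real place $v_1$, and a simply connected semisimple $F$-group $\bG$ with an involution $\sigma$, such that $(\bG(F_{v_1}),\sigma)$ has Lie algebra $(\g g,\sigma)$ and $\bG(F_v)$ is compact for the other real places $v$.
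\item For any such data, $\bG(F)$ has a $\sigma$-stable torsion free congruence subgroup whose $\sigma$-fixed elements lie in the identity component of $\bG(F_{v_1})^\sigma$.
\end{enumerate}
\end{prop}
\begin{proof}
1. In this proof Lie algebras are real. The involutions $\sigma$ and $\theta$ act on the compact form $\g g_u=\g k\oplus i\g p$, and they normalize the maximal torus $J$ of its adjoint group which centralizes $\g c$. A Chevalley basis gives a $\Q$-form of $\g g_u$. The normalizer of $J$ in $\operatorname{Aut}(\g g_u)$ is $JN_0$, where $N_0$ is a finite group of rational automorphisms. Write the elements of the finite group $\langle\sigma,\theta\rangle$ as $g=j_gn_g$. Then $g\mapsto j_g$ is a cocycle with values in the uniquely divisible group $J/J_{\rm tors}$, so it is a coboundary. After conjugating the basis by an element of $J$, we may assume that the $j_g$ have finite order. Their matrix entries are then totally real.

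Thus $\sigma$ and $\theta$ are defined over a totally real field $F$, and we may take $F\ne\Q$. The resulting $F$-form $\g k_F\oplus(i\g p)_F$ is compact at all real places. Choose $u\in F$ positive at $v_1$ and negative at the other real places. The simply connected group with Lie algebra $\g k_F\oplus\sqrt{-u}\,(i\g p)_F$ has the required properties.

2. By Steinberg's theorem, $\bH=\bG^\sigma$ is connected and reductive. Let $\bH^{sc}$ be the simply connected cover of its derived group and $\mathbf Z$ its connected center. The isogeny $\bH^{sc}\times\mathbf Z\to\bH$, $(h,z)\mapsto hz^2$, sends real points into the identity component. Let $\mathbf A$ be its kernel. An arithmetic subgroup of $\bH(F)$ is finitely generated, so it has finite image in $H^1(F,\mathbf A)$. By Chebotarev's theorem, a class which is nontrivial at $v_1$ is nontrivial at some finite place $\ell$. The kernel of $\bH(F_\ell)\to H^1(F_\ell,\mathbf A)$ is open. So finitely many congruence conditions force the class at $v_1$ to be trivial. We intersect a torsion free congruence subgroup satisfying them with its image under $\sigma$.
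\end{proof}

Let $\Ga$ be such a congruence subgroup. As $\bG$ is anisotropic, $\Ga$ is cocompact in $\prod_v\bG(F_v)$. The group $\bG(F_{v_1})$ is a finite cover of $G$, and $\Ga$ projects injectively onto a $\sigma$-stable cocompact lattice of $G$. This lattice satisfies $\Ga\cap G^\sigma\subset H$, and it is compatible by \cite[Lemma 3.4]{DH}. Lemma \ref{tower} and Theorem \ref{main} now give the following.

\begin{theo}\label{occur}
Let $\pi$ be a cohomological relative discrete series of $G/H$ which lies on no de Sitter wall. Every compatible lattice $\Ga$ with $\Ga\cap G^\sigma\subset H$ has a finite index subgroup $\Ga'$ such that $\pi$ occurs in $L^2(\Ga'\bb G)$ with a nonzero period. In particular, this happens for some torsion free cocompact congruence lattice $\Ga'$.
\end{theo}

\section{De Sitter walls and the spaces $G(\C)/G(\R)$.}\label{S6}

Let $F$, $v_1$, $\bG$, $\sigma$ be any data as in Proposition \ref{forms}. In this section $G=\bG(F_{v_1})$, and $H$ is the identity component of $G^\sigma$. Put
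$$\Omega=\prod_{v\ne v_1}\bG(F_v),\qquad \tilde G=G\times\Omega,\qquad \tilde H=H\times\Omega^\sigma .$$
The groups $\Omega$ and $\Omega^\sigma$ are compact and connected. We shall use the fact that automorphisms of $\C$ preserve the nonvanishing of periods of cohomological nature. This is a well known principle (see \cite{GR}). The point here is to use it to move a weight off the walls.

\begin{theo}\label{galois}
Suppose that the real Lie algebra $\g l$ is quasi-split. Let $E$ be an irreducible finite dimensional representation of $G$ with a nonzero $H$-fixed vector. Then there are $\mu\in\Pi(E)$, an irreducible representation $U$ of $\Omega$ and a congruence subgroup $\Ga\subset\bG(F)$ such that $A_\mu\otimes U$ occurs in $L^2(\Ga\bb\tilde G)$ with a nonzero period over $\tilde H$.
\end{theo}
\begin{proof}
\emph{Step 1: a regular weight.} Let $E_1$ be an irreducible representation of $G$ with a nonzero $H$-fixed vector, whose highest weight $\lambda_1\in i\g t^*$ is strictly dominant for some $\Sigma^+$. We claim that
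\begin{equation}\label{van}
r(\tau)\ge R\quad\text{for every $K$-type $\tau$ which is special for }E_1 .
\end{equation}
Let $y$ be a parameter of $\tau$. The weight of $v_y$, on the fundamental Cartan subalgebra $Z_{\g g}(\g c)$, is extremal and $\theta$-fixed. So the stabilizer of $\C v_y$ is a $\theta$-stable parabolic subalgebra $\g l_1+\g u_1$, and $\g u_1\subset\g u_y$. The stabilizer of the line of weight $\lambda_1$ is $\g l+\g u$. Each of the two weights is dominant for some $\theta$-stable positive system. The element of the Weyl group which relates these two systems commutes with $\theta$ and sends $\g l$ to $\g l_1$. Hence $\g l_1$ is an inner form of $\g l$.

By the Iwasawa decomposition, $\dim\g l_1\cap\g p$ is the real rank of $\g l_1$ plus the dimension of the nilradical of a minimal parabolic subalgebra. Among inner forms, both terms are largest for the quasi-split one. Therefore
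$$2r(\tau)\ge2\dim\g u_1\cap\g p=\dim\g p-\dim\g l_1\cap\g p\ge\dim\g p-\dim\g l\cap\g p=2R .$$

\emph{Step 2: conjugation.} The irreducible finite dimensional representations of $\tilde G$ are the products $\tilde E=\bigotimes E_v$ over the embeddings $v:F\to\C$, where $E_v$ is an algebraic representation of $\bG\times_{F,v}\C$. For $s\in\operatorname{Aut}(\C)$, the $\bG(F)$-module $\tilde E^s=\tilde E\otimes_{\C,s}\C$ is of the same kind, with the component $E_v^s$ at $s\circ v$. A vector is fixed by $\tilde H$ if and only if it is fixed by the algebraic group $\operatorname{Res}_{F/\Q}\bG^\sigma$. So this property is preserved by $s$. Group cohomology commutes with the change of scalars by $s$, and the fundamental class of the cycle is integral. Hence the dimensions of the spaces $H^j(\Ga,\tilde E^*)$ and the nonvanishing of $\per_\Ga$ are the same for $\tilde E$ and $\tilde E^s$.

Choose $s$ with $s\circ v_1\ne v_1$. Let $\tilde E=E\otimes U$ have the component $E$ at $v_1$, the component $E_1^{s^{-1}}$ at $s^{-1}\circ v_1$, and trivial components elsewhere. Then $\tilde E^s$ has the component $E_1$ at $v_1$. The roots of $\Omega$ are not de Sitter roots, and $\lambda_1$ is regular. So the relative discrete series of $\tilde G/\tilde H$ attached to $\tilde E^s$ lie on no de Sitter wall. By Proposition \ref{forms}, Lemma \ref{tower} and Corollary \ref{cycles}, there is a torsion free congruence subgroup $\Ga$ with $\per_\Ga\ne0$ for $\tilde E^s$. By (\ref{van}) and Matsushima's formula, its cohomology with coefficients in the dual of $\tilde E^s$ vanishes in degrees less than $R$. Conjugating back, we get
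$$\per_\Ga\ne0\ \text{ on }H^m(\Ga,\tilde E^*),\qquad H^j(\Ga,\tilde E^*)=0\ \text{ for }j<R .$$
By (\ref{per}), $L^2(\Ga\bb\tilde G)$ has a summand $A_\tau\otimes U$, where $\tau$ is special for $E$, such that $\tau$ occurs in $W^m\simeq W^R$ and the period is nonzero on $\tau\otimes U$. This summand contributes to the cohomology in degree $r(\tau)$. So $r(\tau)=R$. Moreover $\tau$ has a nonzero $K_H$-fixed vector, and in particular $\tau'=\tau$.\medskip

\emph{Step 3: $\tau$ belongs to $\Pi(E)$.} Let $y$ be a parameter of $\tau$, and put $y'=-\sigma y$. The highest weight of $E$ lies in $i\g t^*$, so $E\circ\sigma\simeq E^*$. Hence the weights of $W$ are stable under $\gamma\mapsto\gamma'$. The largest eigenvalue of $y'$ in $W$ is therefore $\tau(y)=\tau(y')$, and $\omega_y\otimes v_y$ lies in $W[y']$. This gives $v_y\in E^{\g u_{y'}}$ and $\g u_{y'}\cap\g p\subset\g u_y\cap\g p$. The last two spaces have the same dimension, so they are equal.

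Thus $z=y+y'\in i\g t$ is $K$-dominant, $\g u_z\cap\g p=\g u_y\cap\g p$, and $E^{\g u_z}=\C v_y$. For small $\eta>0$, the element $x_2=z+\eta x$ is regular and $K$-dominant, and it defines a positive system of $\Sigma$. The space $\g u_{x_2}\cap\g p$ contains $\g u_y\cap\g p$, and both have dimension $R$. Also $E^{\g u_{x_2}}=\C v_y$. So $\tau$ is the element of $\Pi(E)$ attached to this positive system.
\end{proof}

\begin{cor}\label{complex}
Suppose that $G$ is a simply connected complex semisimple group and that $H$ is its split real form. For every relative discrete series $\pi$ of $G/H$, there are an irreducible representation $U$ of $\Omega$ and a congruence subgroup $\Ga$ such that $\pi\otimes U$ occurs in $L^2(\Ga\bb\tilde G)$ with a nonzero period. If the weight $\lambda$ of $\pi$ is regular, one can take $U$ trivial.
\end{cor}
\begin{proof}
Here $\g t$ is a Cartan subalgebra of $\g k$, the algebra $\g l$ is abelian, and $\Sigma$ is the root system of $K$. So there is only one $\Sigma^+$ to consider, and each $\Pi(E)$ has at most one element. We have $\rho(\g u)=2\rho(\g u\cap\g p)=2\rho_K$, and $M$ is the $2$-torsion subgroup of $\exp\g t$. By Theorem \ref{DS}, the parameter of $\pi$ is such that $\lambda+2\rho_K$ is twice a regular dominant weight. Hence $\lambda=2\kappa$, where $\kappa$ is a dominant weight.

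Let $E_\kappa$ be the holomorphic representation of highest weight $\kappa$. Let $G$ act on $E=\operatorname{End}(E_\kappa)$ by $g\cdot A=gA\sigma(g)^{-1}$. This representation is irreducible, it has highest weight $\lambda$, and $H$ fixes the identity. So $\pi$ is the only $A_\mu$ with $\mu\in\Pi(E)$, and Theorem \ref{galois} applies. The last assertion is Theorem \ref{occur}.
\end{proof}

Split real forms are the only ones for which $G_\C/G_\R$ has relative discrete series, and none of these representations has a relative pseudocoefficient \cite[\S6]{DH}.

\end{document}
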